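\documentclass[twoside]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathbb U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Le}{\leqslant}
\newcommand{\Ge}{\geqslant}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\GL}{GL}

\title{\bfseries\sffamily\large PERIODIC PARAMETERS AND ALGEBRAIC INDEPENDENCE\\ FOR NONLINEAR DIFFERENCE EQUATIONS}
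\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, if $f_1,\ldots,f_n$ are transcendental series satisfying algebraic Mahler equations, then $f_1(c_1z),\ldots,f_n(c_nz)$ are algebraically independent over $\C(z)$ unless some $c_i/c_j$, $i\ne j$, is a root of unity. The equations may be nonlinear and implicit, of any orders and in any bases. We deduce that these series remain independent over all Puiseux series solutions of algebraic $q$-difference equations with $q$ not a root of unity.
\end{abstract}

\noindent{\footnotesize\textbf{\textit{2020 Mathematics Subject Classification:}} Primary 12H10; Secondary 11J85, 39A13.}

\section{Introduction}

This paper shows that, for solutions of arbitrary algebraic Mahler equations, periodic parameters are the only source of algebraic relations among dilates. No assumption is made on the order, the degree or the shape of the equations. As a consequence, we obtain an algebraic independence theorem for Mahler and $q$-difference equations in which both sides are nonlinear.

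Let us describe the results. An algebraic Mahler equation in base $k\Ge2$ is an equation
\begin{equation}\label{eq:mahler}
\Phi\big(z,f(z),f(z^k),\ldots,f(z^{k^n})\big)=0,
\end{equation}
where $\Phi$ is a nonzero polynomial over $\C$. Generating series of automatic sequences, inverse B\"ottcher coordinates of rational maps, and Fourier expansions of classical modular forms all satisfy such equations. Let $\cF$ be the field of algebraic functions of $z$. Let $\cM$ be the algebraic closure of the field generated by all Puiseux series solutions of all equations~\eqref{eq:mahler}, in all bases, and put
$$
\cM^{(c)}=\{f(cz)\mid f\in\cM\},\qquad c\in\C^*.
$$
When $\zeta$ is a root of unity, $f(z)$ and $f(\zeta z)$ can be related. For instance, $f=\sum_{n\Ge0}z^{2^n}$ satisfies $f(z)-f(-z)=2z$, and the modular invariant $j(z)=z^{-1}+744+\cdots$ is algebraically dependent with every $j(\zeta z)$. Our main result, Theorem~\ref{thm:main}, is the following dichotomy.
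\begin{quote}\it
If $c/c'$ is a root of unity, then $\cM^{(c)}=\cM^{(c')}$. If $c_1,\ldots,c_n$ are pairwise distinct modulo roots of unity, then $\cM^{(c_1)},\ldots,\cM^{(c_n)}$ are linearly disjoint over $\cF$.
\end{quote}
In particular, a solution of~\eqref{eq:mahler} that also satisfies a nontrivial algebraic $q$-difference equation
\begin{equation}\label{eq:qdiff}
\Psi\big(z,f(z),f(qz),\ldots,f(q^mz)\big)=0,
\end{equation}
with $q\in\C^*$ not a root of unity, is an algebraic function. More generally, Theorem~\ref{thm:q} says that the field generated by all the $\cM^{(c)}$ is linearly disjoint over $\cF$ from the field generated by all Puiseux series solutions of all equations~\eqref{eq:qdiff}. Theorem~\ref{thm:monomial} determines exactly which pairs of substitutions $z\mapsto az^k$, $z\mapsto bz^l$ with $k\Ge2$ admit a common transcendental solution of algebraic difference equations.

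The relations among $f(z),f(\zeta z),f(\zeta^2z),\ldots$ were studied for linear $q$-difference equations by Antieau, Ovchinnikov, and Trushin~\cite{AOT}, by means of a Galois theory with periodic parameters. Ovchinnikov and Wibmer~\cite{OW} treated a parameter of infinite order. Sch\"afke and Singer~\cite{SS} proved that a series satisfying linear equations for two independent operators of the same type is rational. Combining these tools, Adamczewski, Dreyfus, Hardouin, and Wibmer~\cite{ADHW} proved algebraic independence for such pairs of operators. Their method needs one of the two equations to be linear. Medvedev, Nguyen, and Scanlon~\cite{MNS} treated two Mahler bases when one of the equations is $f(z^k)=P(z,f(z))$ with a non-exceptional polynomial $P$.

Two special cases of the independence of the $f_i(c_iz)$ follow from earlier work. For linear Mahler equations with algebraic coefficients and algebraic $c_i$, one can use the results of Adamczewski and Faverjon on values of Mahler functions; their theorem in~\cite{AF} is also the model for our formulation by linear disjointness. For $f_i=j$, one can use Pila's Ax--Lindemann theorem~\cite{Pila}. A general equation~\eqref{eq:mahler} comes with neither a linear Galois group nor a differential equation, and its solutions can have branch points inside the unit disc, so we argue differently.

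We first linearize a relation among dilates by passing to K\"ahler differentials. The Mahler equation reproduces the relation with the $c_i$ replaced by $c_i^{k^m}$, for every $m$. Twisting by characters of finite order then reduces the problem to a single dilation. Next, the integrality of the distant degree of Chatzidakis and Hrushovski~\cite{CH}, which is the field version of Willis's scale~\cite{Willis}, turns the resulting implicit $q$-difference equation into a rational system. Finally, a Borel--Dwork argument~\cite{Dwork} applies to this system, as in the work of B\'ezivin and Boutabaa~\cite{BB} on linear equations. The reduction to one dilation is an analogue of Schmidt's theorem on mixing shapes~\cite{Schmidt}. Ledrappier's counterexample in positive characteristic~\cite{Ledrappier} has an analogue as well (Example~\ref{ex:charp}).

We do not classify the relations inside $\cM$ itself, such as those among the $f(\zeta z)$ or between two bases. These include all modular equations.

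Section~\ref{sec:defs} fixes notation and translates difference algebraicity into the language of differential forms. Section~\ref{sec:arith} contains the arithmetic part of the proof. In Section~\ref{sec:twists}, we develop the twisting argument and prove the main theorem. Applications to $q$-difference equations and to monomial substitutions, followed by examples, are in Section~\ref{sec:app}.

\section{Basic definitions}\label{sec:defs}

\subsection{Difference algebraic series}
Let $\cP=\bigcup_{d\Ge1}\C((z^{1/d}))$ be the field of Puiseux series, $\cF_0=\bigcup_{d\Ge1}\C(z^{1/d})$, and $\cF\subset\cP$ the algebraic closure of $\C(z)$. We call a subfield of $\cP$ \emph{closed} if it contains $\cF$ and is algebraically closed. The smallest closed field containing a set $S$ is written $\langle S\rangle$.

For $\lambda\in\C$ and an integer $k\Ge1$, define automorphisms of $\cP$ by
$$
\sigma_\lambda\Big(\sum a_rz^r\Big)=\sum a_re^{\lambda r}z^r,\qquad
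\mu_k\Big(\sum a_rz^r\Big)=\sum a_rz^{kr}.
$$
They preserve $\cF_0$ and $\cF$. The $\sigma_\lambda$ commute with each other, and so do the $\mu_k$, while
\begin{equation}\label{eq:comm}
\mu_k^{-1}\sigma_\lambda=\sigma_{k\lambda}\,\mu_k^{-1}.
\end{equation}

\begin{definition}
Let $\tau$ be one of these automorphisms. A series $f\in\cP$ is \emph{$\tau$-algebraic} if the family $f,\tau f,\tau^2f,\ldots$ is algebraically dependent over $\C(z)$. Let $\cP_\tau$ be the set of such series, and put
$$
\cM_k=\cP_{\mu_k},\qquad \cM=\langle\cM_2\cup\cM_3\cup\cdots\rangle.
$$
\end{definition}

\subsection{Differential forms}
Let $\Omega=\Omega_{\cP/\cF}$ be the $\cP$-vector space of K\"ahler differentials of the abstract field extension $\cP/\cF$. For a subfield $L$, let $\Omega(L)$ be the $\cP$-span of $\{df\mid f\in L\}$. Since the characteristic is zero, series are algebraically independent over $\cF$ exactly when their differentials are linearly independent over $\cP$. As $\cF$ is algebraically closed, it follows that closed fields $L_i$ are linearly disjoint over $\cF$ exactly when the sum of the spaces $\Omega(L_i)$ is direct \cite[Chapter~VIII]{Lang}.

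Each $\tau$ as above acts semilinearly and bijectively on $\Omega$. Call $\omega\in\Omega$ \emph{$\tau$-finite} if the forms $\tau^n\omega$, $n\in\Z$, span a space of finite dimension. The $\tau$-finite forms make up a subspace, and $f\in\cP_\tau$ if and only if $df$ is $\tau$-finite. Hence $\cP_\tau$ is a closed field. It is the directed union of the closed fields $K$ of finite transcendence degree over $\cF$ such that $\tau K=K$.

The next lemma recovers series from forms. It is an algebraic counterpart of an integrability theorem in control theory~\cite{AKM}, and its proof imitates the construction of the Pinsker algebra in ergodic theory.

\begin{lemma}\label{lem:forms}
Let $L$ be a closed field with $\tau L=L$. Then every $\tau$-finite form in $\Omega(L)$ belongs to $\Omega(L\cap\cP_\tau)$.
\end{lemma}
\begin{proof}
Put $E=L\cap\cP_\tau$ and work in $\Omega/\Omega(E)=\Omega_{\cP/E}$. If the lemma fails, then $\Omega(L)/\Omega(E)$ contains a finite-dimensional subspace $W\ne0$ with $\tau W=W$. Choose a finite tuple $a$ in $L$ such that $W$ lies in the span of $da$, and put
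$$
L_n=\langle E,\tau^na,\tau^{n+1}a,\ldots\rangle,\qquad L_\infty=\bigcap\nolimits_{n\Ge0}L_n.
$$
The space $W=\tau^nW$ also lies in the span of $d\tau^na$. Therefore,
\begin{equation}\label{eq:drop}
\trdeg(a/L_n)<\trdeg(a/E)\quad\text{for all } n.
\end{equation}

We claim that $L_\infty=E$. Let $h(n)=\trdeg(a,\ldots,\tau^{n-1}a/E)$ and $h_1=\trdeg(a/L_1)$. The difference $h(n+1)-h(n)=\trdeg(a/E(\tau a,\ldots,\tau^na))$ equals $h_1$ for large $n$. So $h(n)\Le h_1n+b$ for some constant $b$. On the other hand,
$$
\trdeg(a,\ldots,\tau^{n-1}a/L_n)=\sum_{i=0}^{n-1}\trdeg(\tau^ia/L_{i+1})=h_1n.
$$
Take $s$ elements of $L_\infty$ that are algebraically independent over $E$. They lie in every $L_n$, and they are algebraic over $E(a,\ldots,\tau^{n-1}a)$ for large $n$. Thus $h(n)\Ge s+h_1n$, and $s\Le b$. So $L_\infty$ has finite transcendence degree over $E$, and $\tau L_\infty=L_\infty$. For $f\in L_\infty$, a nontrivial linear combination of the $\tau^idf$ therefore lies in $\Omega(E)$ and is $\tau$-finite. Then $df$ is $\tau$-finite, and $f\in E$. This proves the claim.

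The left side of~\eqref{eq:drop} is nondecreasing in $n$, so it is constant for $n\Ge n_0$. For such $n$, the loci of $a$ over the fields $L_n$ are nested, geometrically irreducible varieties of the same dimension. They are thus all equal to one variety $X$. The field of definition of $X$ is contained in every $L_n$, hence in $E$. This gives $\trdeg(a/E)\Le\dim X$, contrary to~\eqref{eq:drop}.
\end{proof}

\subsection{Periodic parameters}
\begin{lemma}\label{lem:periodic}
The fields $\cM_k$ and $\cM$ are stable under all $\mu_l^{\pm1}$, under $\partial=z\,d/dz$, and under $\sigma_\lambda$ for all $\lambda\in2\pi i\Q$.
\end{lemma}
\begin{proof}
It is enough to treat $\cM_k$. Write $\mu=\mu_k$, take $f\in\cM_k\cap\C((z^{1/d}))$, and let $K=\langle f,\mu f,\ldots\rangle$. Then $K$ has finite transcendence degree and $\mu K=K$. The fields $\mu_l^{\pm1}K$ and $\langle K,\partial K\rangle$ also have finite transcendence degree and are stable under $\mu$, the latter because $\partial\mu=k\mu\partial$. So they lie in $\cM_k$.

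Write $\lambda=\lambda'+\lambda''$ in such a way that $k^m\lambda'$ and $(k^n-1)\lambda''$ belong to $2\pi i d\,\Z$ for some $m,n\Ge1$. The automorphism $\sigma_{\lambda'}$ fixes $\mu^sf$ for $s\Ge m$, so it preserves $\mu^mK=K$. By~\eqref{eq:comm}, $\sigma_{\lambda''}$ commutes with $\mu^n$ on $\C((z^{1/d}))$. Hence $\sigma_\lambda K=\sigma_{\lambda''}K$ is stable under $\mu^n$, and it lies in $\cM_k$.
\end{proof}

For $c=e^\lambda$, we now define $\cM^{(c)}=\sigma_\lambda\cM$. By Lemma~\ref{lem:periodic}, this field depends only on the class of $c$ modulo the group $\U$ of roots of unity. Fix a $\Q$-subspace $\Lambda\subset\C$ with
$$
\C=2\pi i\Q\oplus\Lambda,\qquad\text{so that}\qquad \C^*=\U\times\exp(\Lambda).
$$

\subsection{Rings of difference operators}
For a finitely generated subgroup $\Delta\subset\C$, let $\cP[\Delta]$ be the ring of finite formal sums $\sum_{\delta\in\Delta}a_\delta\sigma_\delta$, $a_\delta\in\cP$, with
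$$
(a\sigma_\delta)(b\sigma_{\delta'})=a\,\sigma_\delta(b)\,\sigma_{\delta+\delta'}.
$$
It is an iterated skew Laurent polynomial ring over a field. So it is a Noetherian domain, and it has an Ore skew field of fractions $Q(\Delta)$; see~\cite{GW}. All modules are left modules, and $\Omega$ is one of them.

A form is \emph{$\Delta$-torsion} if a nonzero element of $\cP[\Delta]$ kills it. By the Ore condition, these forms make up a subspace of $\Omega$. This subspace is mapped into itself by every $\sigma_\lambda$ and, by~\eqref{eq:comm}, by every $\mu_k^{-1}$. For $\gamma\ne0$, a form is $\Z\gamma$-torsion if and only if it is $\sigma_\gamma$-finite.

\section{Arithmetic of solutions}\label{sec:arith}
In this section, $k\Ge2$ is fixed, $\mu=\mu_k$, and $\nu=\mu^{-1}$.

\subsection{Arithmetic series}
For a polynomial $p$ over $\Z$, let $\|p\|$ be the sum of the absolute values of its coefficients.

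\begin{definition}
A power series $\sum_{n\Ge0}a_nz^n$ is \emph{arithmetic} if there are $x\in\C^s$, an integer $A\Ge1$, and polynomials $p_n\in\Z[X_1,\ldots,X_s]$ such that
\begin{equation}\label{eq:arith}
a_n=p_n(x),\qquad \deg p_n\Le A(n+1),\qquad \|p_n\|\Le A^{n+1}.
\end{equation}
Let $\cE$ be the set of $f\in\cP$ such that $z^m\mu_d(f)$ is an arithmetic power series for some $m,d\Ge1$.
\end{definition}

Arithmetic power series form a ring that contains $\C[z]$ and is stable under $f\mapsto f(cz)$, $f\mapsto f(z^d)$, and $f\mapsto(f-f(0))/z$. Consequently, $\cE$ is a ring that contains $\C[z]$ and is stable under all $\sigma_\lambda$ and $\mu_l^{\pm1}$. The following is a version of Eisenstein's theorem.

\begin{proposition}\label{prop:eisenstein}
If $f\in\cP$ satisfies $\Phi(f,\mu f,\ldots,\mu^nf)=0$ for a nonzero $\Phi\in\cE[Y_0,\ldots,Y_n]$, then $f\in\cE$. In particular, $\cE$ is a closed field containing $\cM_k$.
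\end{proposition}
\begin{proof}
Choose such a relation of least total degree. After applying a power of $\nu$, we may assume that $Y_0$ occurs in $\Phi$. Then $\partial\Phi/\partial Y_0$ does not vanish at $(f,\ldots,\mu^nf)$. Replace $z$ by a power of $z$, and multiply $f$ and the relation by powers of $z$. We may then assume that $f$ is a power series and that the coefficients of $\Phi$ are arithmetic power series.

Let $v$ be the order at $z=0$ of $(\partial\Phi/\partial Y_0)(f,\ldots,\mu^nf)$. Write $f=f_0+z^{v+1}g$ with $f_0\in\C[z]$ and $g\in z\C[[z]]$. Since $k\Ge2$, Taylor expansion at $(f_0,\ldots,\mu^nf_0)$ gives
$$
0=\Phi_0+\Phi_1z^{v+1}g+z^{2v+2}G(g,\mu g,\ldots,\mu^ng).
$$
Here $\Phi_0$, $\Phi_1$, and the coefficients of the polynomial $G$ are arithmetic, and $\Phi_1=cz^v+\cdots$ with $c\ne0$. The equation shows that $z^{2v+2}$ divides $\Phi_0$. Dividing by $cz^{2v+1}$, we get
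\begin{equation}\label{eq:fixed}
g=zH(g,\mu g,\ldots,\mu^ng),
\end{equation}
where $H$ is a polynomial with arithmetic coefficients.

Using~\eqref{eq:arith} with a common $x$ and $A$, lift $H$ to a polynomial $\tilde H$ over $\Z[X][[z]]$. The lifted equation has a unique solution $\tilde g=\sum_{m\Ge1}p_m(X)z^m$. It is the $z$-adic limit of the iterates of the right side starting from $0$, and it specializes to $g$ at $X=x$.

The series $\sum r_m(X)z^m$ with $\deg r_m\Le Am$ form a $z$-adically closed ring. This ring is stable under $\mu$ and contains the coefficients of $z\tilde H$. Hence $\deg p_m\Le Am$. For $0<\eta\Le1$, the norm $\sum\|r_m\|\eta^m$ is submultiplicative and is not increased by $\mu$. For small $\eta$, the norms of the coefficients of $z\tilde H$ add up to at most $1$. Then all the iterates have norm at most $1$, and $\|p_m\|\Le\eta^{-m}$. So $g$ and $f$ are arithmetic.

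The case $n=0$ shows that $\cE$ is a field and is algebraically closed.
\end{proof}

\subsection{Rational $q$-difference systems}
\begin{proposition}\label{prop:rational}
Let $\lambda\notin2\pi i\Q$, and let $u=(u_1,\ldots,u_s)$ be a tuple in $\cE$ such that $\sigma_\lambda u_i\in\cF_0(u)$ for all $i$. Then all $u_i$ belong to $\cF$.
\end{proposition}
\begin{proof}
Replace $z$ by a power of $z$, and multiply the $u_i$ by powers of $z$. We may then assume that the $u_i$ are arithmetic power series, with a common $x$ and $A$, and that
\begin{equation}\label{eq:system}
u_i(qz)\in K(z,u_1,\ldots,u_s)\quad\text{for all }i.
\end{equation}
Here $q$ is not a root of unity, and $K\subset\C$ is a finitely generated field containing $q$ and $x$. Let $\sum a_nz^n$ be one of the $u_i$, and let $H_n=\det(a_{i+j})_{0\Le i,j<n}$. By Kronecker's rationality criterion, it suffices to prove that $H_n=0$ for all large $n$.

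\emph{Local estimate.} Let $\iota$ embed $K$ into $\C$ or into a complete algebraically closed non-archimedean field, with $|\iota q|>1$. We claim that
\begin{equation}\label{eq:hankel}
|\iota H_n|^{1/n^2}\to0.
\end{equation}
By~\eqref{eq:arith}, the series $\iota u_i$ converge near $0$. If they are meromorphic on a disc of radius $R$, then~\eqref{eq:system} shows that they are meromorphic on the disc of radius $|\iota q|R$. So they are meromorphic on every disc. Given $R>1$, there is thus a polynomial $B$ with $B(0)=1$ such that
$$
B(z)\sum\iota(a_n)z^n=\sum b_nz^n,\qquad |b_n|=O(R^{-n}).
$$
Row operations replace $\iota a_{i+j}$ by $b_{i+j}$ in all rows with $i\Ge\deg B$, without changing the determinant. The entries of the other rows are at most $e^{O(n)}$ in absolute value. Hence $|\iota H_n|\Le n!\,e^{O(n)}R^{-n(n-1)/2}$. Since $R$ is arbitrary,~\eqref{eq:hankel} follows.

\emph{Global estimate.} Let $T=(T_1,\ldots,T_m)$ be a transcendence basis of $K$ over $\Q$, with $T_1=q/2$ if $q$ is transcendental. Choose $0\ne b\in\Z[T]$ such that all $bx_i$ are integral over $\Z[T]$. By~\eqref{eq:arith}, $b^{An^2}H_n$ is the value at $(b,bx)$ of a homogeneous polynomial over $\Z$ of degree $An^2$ and norm at most $n!A^{n^2}$. Therefore,
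$$
N_n=\mathrm{Norm}_{K/\Q(T)}\big(b^{An^2}H_n\big)\in\Z[T].
$$
Almost every point $t$ of the torus $|t_1|=\cdots=|t_m|=1$ has algebraically independent coordinates. (The torus is a point if $m=0$.) For such $t$, the number $N_n(t)$ is the product of the $\iota(b^{An^2}H_n)$ over the embeddings $\iota\colon K\to\C$ with $\iota T=t$. By integrality, the numbers $|\iota b|$ and $|\iota(bx_i)|$ are bounded independently of $t$ and $\iota$. So each factor is at most $e^{O(n^2)}$ in absolute value, uniformly. Thus, for some $C$, the values of $N_n$ on the torus, and hence also its coefficients, are bounded by $e^{Cn^2}$.

Suppose that $H_n\ne0$ for infinitely many $n$, and consider only these $n$. Assume first that $q$ is transcendental or has a complex conjugate of modulus greater than $1$. Then, for almost every $t$, one of the above embeddings has $|\iota q|>1$. By~\eqref{eq:hankel}, $n^{-2}\log|N_n(t)|\to-\infty$ almost everywhere. By Fatou's lemma, the mean of $\log|N_n|$ over the torus is negative for large $n$. This is impossible, because a nonzero polynomial over $\Z$ has Mahler measure at least $1$.

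In the remaining case, $q$ is algebraic, and it is not an algebraic integer, by Kronecker's theorem. So there are a prime $p$ and an embedding $\iota$ of $K$ that induces the $p$-adic Gauss norm $|\cdot|_p$ on $\Q(T)$ and has $|\iota q|>1$. All conjugates of $b^{An^2}H_n$ have absolute value at most $1$, so~\eqref{eq:hankel} gives $|N_n|_p^{1/n^2}\to0$. But $N_n$ has a nonzero integer coefficient of size at most $e^{Cn^2}$, whence $|N_n|_p\Ge e^{-Cn^2}$. This is again a contradiction.
\end{proof}

\subsection{Implicit $q$-difference equations}
To pass from implicit equations to rational systems, we use the following result.

\begin{theorem}[{\cite[Theorem~1.9 and Proposition~1.10]{CH}}]\label{thm:CH}
Let $\sigma$ be an automorphism of a field, $K$ a subfield with $\sigma K=K$, and $b$ a finite tuple such that $\sigma b$ is algebraic over $K(b)$. Then the distant degree
$$
\lim_{n\to\infty}[K(b,\sigma^nb):K(b)]^{1/n}
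$$
exists and is a positive integer. If it equals $1$, then there is a finite tuple $c$ in $K(b,\sigma b,\ldots)$ such that $b$ is algebraic over $K(c)$ and $\sigma c$ lies in $K(c)$.
\end{theorem}

\begin{proposition}\label{prop:bounded}
Let $u\in\cE$ and $\sigma=\sigma_\lambda$ with $\lambda\notin2\pi i\Q$. Suppose that there is a constant $C$ such that all the fields
$$
L_m=\cF_0\big(\sigma^i\nu^mu\mid i\in\Z\big),\qquad m\Ge0,
$$
have transcendence degree at most $C$ over $\cF_0$. Then $u\in\cF$.
\end{proposition}
\begin{proof}
By the hypothesis for $m=0$, there is a tuple $a=(u,\sigma u,\ldots,\sigma^su)$ for which $d=[\cF_0(a,\sigma a):\cF_0(a)]$ is finite. Fix $N=k^m$ with $d^C<2^N$, and put $a'=\nu^ma$. By~\eqref{eq:comm}, $a'$ is a tuple in $L_m$, and
$$
[\cF_0(a',\sigma^Na'):\cF_0(a')]=d.
$$
Choose a transcendence basis of $L_m$ over $\cF_0$ of the form $(\sigma^i\nu^mu)_{i\in I}$, so that $|I|\Le C$. Let $b$ be the concatenation of the tuples $\sigma^ia'$, $i\in I$. Then $L_m$ is algebraic over $\cF_0(b)$, and so, in particular, is $\sigma b$. Moreover, $[\cF_0(b,\sigma^Nb):\cF_0(b)]\Le d^C$. Iterating, we obtain
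$$
[\cF_0(b,\sigma^{Nn}b):\cF_0(b)]\Le d^{Cn}\quad\text{for all }n\Ge1.
$$
The distant degree of $b$ with respect to $\sigma$ is therefore at most $d^{C/N}<2$, so it equals $1$. The tuple $c$ given by Theorem~\ref{thm:CH} lies in $L_m\subset\cE$. By Proposition~\ref{prop:rational}, it lies in $\cF$. Hence $L_m\subset\cF$, and $u\in\cF$.
\end{proof}

\section{Twists by characters of finite order}\label{sec:twists}
Throughout this section, $\Gamma\subset\Lambda$ is a finitely generated subgroup, equipped with a translation-invariant total order.

\subsection{An invariant of difference modules}\label{sec:invariant}
For $a\in\cP^*$, let $\varepsilon(a)\in\U$ be the image of the lowest coefficient of $a$ under the projection $\C^*=\U\times\exp(\Lambda)\to\U$. This defines a homomorphism that is the identity on $\U$. Since $\Lambda$ is a $\Q$-vector space, $\varepsilon(\sigma_\gamma a)=\varepsilon(a)$ for all $\gamma\in\Gamma$.

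If $0\ne\rho\in\cP[\Gamma]$ has highest term $a\sigma_\gamma$, put $\varepsilon(\rho)=\varepsilon(a)$ and $e(\rho)=\gamma$. The pair $(\varepsilon,e)$ respects products, so it extends to a group homomorphism
$$
\theta=(\varepsilon,e)\colon Q(\Gamma)^*\to\U\times\Gamma.
$$
Its target is commutative, so it is invariant under conjugation by every $\sigma_\gamma$, $\gamma\in\Gamma$.

Let $\Delta\subset\Gamma$ be a subgroup and $\varphi\colon\Delta\to\Z$ a surjective homomorphism. Choose $\delta_1\in\Delta$ with $\varphi(\delta_1)=1$, and put $t=\sigma_{\delta_1}$. Inverting the nonzero elements of $\cP[\ker\varphi]$ in $\cP[\Delta]$ gives the skew Laurent polynomial ring
$$
R_\varphi=D_\varphi[t,t^{-1}],\qquad D_\varphi=Q(\ker\varphi).
$$
We write $X\mapsto X_\varphi$ for the corresponding localization of $\cP[\Delta]$-modules. It is exact, and the kernel of $X\to X_\varphi$ is the $(\ker\varphi)$-torsion of $X$. For $0\ne\rho\in\cP[\Delta]$, division with remainder gives
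\begin{equation}\label{eq:width}
\dim_{D_\varphi}\big(\cP[\Delta]/\cP[\Delta]\rho\big)_\varphi=\max\varphi(\operatorname{supp}\rho)-\min\varphi(\operatorname{supp}\rho).
\end{equation}
In particular, $X_\varphi$ has finite dimension over $D_\varphi$ when $X$ is a finitely generated torsion module.

We use the Dieudonn\'e determinant $\det\colon\GL_d(D)\to D^*/[D^*,D^*]$ of a skew field $D$ \cite[Chapter~IV]{Artin}. It is a homomorphism, it sends a diagonal matrix to the product of its entries, and it commutes with automorphisms of $D$.

\begin{definition}
Let $W$ be an $R_\varphi$-module of finite dimension $d\Ge1$ over $D_\varphi$. Write a basis of $W$ as a column $b$, and let $tb=Ab$ with $A\in\GL_d(D_\varphi)$. Put
$$
\theta(W)=(\varepsilon(W),e(W))=\theta(t)^d\,\theta(\det A)^{-1}\in\U\times\Delta.
$$
\end{definition}

A change of basis replaces $A$ by $(tBt^{-1})AB^{-1}$, so $\theta(W)$ depends only on the isomorphism class of $W$. Note that
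\begin{equation}\label{eq:edge}
\varphi(e(W))=d\ne0.
\end{equation}
Leading exponents of Dieudonn\'e determinants are used in a similar way to define polytope invariants in topology; see~\cite{FL}.

A character $\chi\colon\Delta\to\U$ defines an automorphism $\hat\chi\colon a\sigma_\delta\mapsto\chi(\delta)a\sigma_\delta$ of $\cP[\Delta]$, which extends to $R_\varphi$. For a module $X$, the \emph{twist} $X^\chi$ is the same abelian group, with $\rho$ acting as $\hat\chi^{-1}(\rho)$. Twisting preserves submodules and commutes with localization. We have $e(\hat\chi\rho)=e(\rho)$ and $\varepsilon(\hat\chi\rho)=\chi(e(\rho))\varepsilon(\rho)$, and the matrix of $t$ on $W^\chi$ is $\chi(\delta_1)^{-1}\hat\chi(A)$. Therefore,
\begin{equation}\label{eq:twist}
e(W^\chi)=e(W),\qquad \varepsilon(W^\chi)=\chi(e(W))\,\varepsilon(W).
\end{equation}

\subsection{Reduction to one dilation}
Let $k\Ge2$ and $\nu=\mu_k^{-1}$. Define an injective endomorphism of $\cP[\Gamma]$, with image $\cP[k\Gamma]$, by $\nu(a\sigma_\gamma)=\nu(a)\sigma_{k\gamma}$. By~\eqref{eq:comm},
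$$
\nu(\rho\omega)=\nu(\rho)\,\nu(\omega),\qquad \rho\in\cP[\Gamma],\ \omega\in\Omega.
$$

\begin{proposition}\label{prop:module}
Let $M\subset\Omega$ be a finitely generated $\cP[\Gamma]$-module with $\nu M\subset M$. Suppose that $M$ contains a nonzero $\Gamma$-torsion form. Then there is $0\ne\gamma\in\Gamma$ such that
\begin{enumerate}
\item $M$ contains a nonzero $\sigma_\gamma$-finite form;
\item for every $\sigma_\gamma$-finite $\omega\in M$, the dimension of $\cP[\Z\gamma]\,\nu^m\omega$ over $\cP$ is bounded independently of $m\Ge0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a subgroup $\Delta\subset\Gamma$ of least rank such that the space $M'$ of $\Delta$-torsion forms in $M$ is nonzero. The rank is at least $1$. The space $M'$ is a finitely generated $\cP[\Gamma]$-module, and $\nu M'\subset M'$. By minimality of the rank, $M'$ embeds into $M'_\varphi$ for every surjection $\varphi\colon\Delta\to\Z$.

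\emph{Step 1. For every $\varphi$, the set $\Theta_\varphi$ of invariants $\theta(W)$ of the simple subquotients $W$ of $M'_\varphi$ is finite.}

We have $M'=\sum_{\gamma\in\Gamma}\sigma_\gamma Z$ for a finitely generated torsion $\cP[\Delta]$-module $Z$. So each $W$ is a composition factor of some $(\sigma_\gamma Z)_\varphi$. The bijection $\sigma_\gamma$ carries a composition series of $Z_\varphi$ to one of $(\sigma_\gamma Z)_\varphi$. It replaces the matrix $A$ of each factor by $\sigma_\gamma A\sigma_\gamma^{-1}$, which does not change $\theta$. Thus $\Theta_\varphi$ is the set of invariants of the composition factors of $Z_\varphi$.

\emph{Step 2. Modules that are invariant under twisting.}

Fix $\varphi$, a form $0\ne\omega\in M'$, and $0\ne\rho\in\cP[\Delta]$ with $\rho\omega=0$. Let $w$ be the number~\eqref{eq:width}. For $N=k^m$, put
$$
X_m=\cP[\Delta]\,\nu^m\omega\subset M',\qquad Y_m=\cP[\Delta]/\cP[\Delta]\,\nu^m(\rho).
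$$
Then $X_m$ is a nonzero quotient of $Y_m$. The support of $\nu^m(\rho)$ is $N\cdot\operatorname{supp}\rho$. Let $G_N$ be the group of characters of $\Delta/N\Delta$. Every $\hat\chi$ with $\chi\in G_N$ fixes $\nu^m(\rho)$. Hence
\begin{equation}\label{eq:Y}
\dim_{D_\varphi}(Y_m)_\varphi=Nw,\qquad Y_m^\chi\cong Y_m\quad\text{for all }\chi\in G_N.
\end{equation}

\emph{Step 3. The rank of $\Delta$ is $1$.}

Suppose that the rank is at least $2$. Let $S\subset\Delta$ be the finite set of second components of the elements of $\Theta_\varphi$. For each $\alpha\in S$, choose a surjection $\psi_\alpha\colon\Delta\to\Z$ with $\psi_\alpha(\alpha)=0$. These choices do not depend on $m$.

Among the nonzero submodules $X\subset X_m$, take one for which the sum of the dimensions of $X_\varphi$ and of all the $X_{\psi_\alpha}$ is least. Each of these localizations is then simple: a nonzero proper submodule of one of them would meet $X$ in a nonzero module with a smaller sum. Put
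$$
\alpha=e(X_\varphi)\in S,\qquad \psi=\psi_\alpha,\qquad \beta=e(X_\psi).
$$
By~\eqref{eq:edge}, $\alpha\ne0$ and $\psi(\beta)\ne0=\psi(\alpha)$. So $\alpha$ and $\beta$ are linearly independent. By Step~1, the pair $(\alpha,\beta)$ lies in a finite set that does not depend on $m$. Hence the index of $\Z\alpha+\Z\beta$ in $(\Q\alpha+\Q\beta)\cap\Delta$ is at most a constant $C$. It follows that $\alpha$ and $\beta$ generate a subgroup of $\Delta/N\Delta$ of order at least $N^2/C$. Equivalently, the pair $(\chi(\alpha),\chi(\beta))$ takes at least $N^2/C$ values as $\chi$ runs over $G_N$.

Suppose that $g\colon X_\varphi^\chi\to X_\varphi^{\chi'}$ is an isomorphism. Clearing a denominator, we see that $g(X^\chi)\cap X^{\chi'}\ne0$. So $X^\chi$ and $X^{\chi'}$ have isomorphic nonzero submodules. Localize these at $\psi$. Since $X$ embeds into the simple module $X_\psi$, we obtain $X_\psi^\chi\cong X_\psi^{\chi'}$. Applying~\eqref{eq:twist} at both $\varphi$ and $\psi$ gives $\chi(\alpha)=\chi'(\alpha)$ and $\chi(\beta)=\chi'(\beta)$.

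The simple modules $X_\varphi^\chi$, $\chi\in G_N$, therefore fall into at least $N^2/C$ isomorphism classes. By~\eqref{eq:Y}, they are all composition factors of $(Y_m)_\varphi$. So $N^2/C\Le Nw$, which is false for large $m$.

\emph{Step 4. The dimension of $X_m$ is bounded.}

We now have $\Delta=\Z\gamma$ with $\varphi(\gamma)=1$, which proves the first assertion. Here $D_\varphi=\cP$, localization does nothing, and $e(W)=(\dim W)\gamma$. For $\zeta\in\U$ and $d\Ge1$, let $n(\zeta,d)$ be the number of composition factors of $Y_m$ with invariant $(\zeta,d\gamma)$, counted with multiplicity. By~\eqref{eq:twist} and~\eqref{eq:Y},
$$
n(\zeta,d)=n\big(\chi(\gamma)^d\zeta,d\big)\quad\text{for all }\chi\in G_N.
$$
The number $\chi(\gamma)^d$ takes at least $N/d$ values, and each of the factors in question has dimension $d$. So $(N/d)\cdot d\cdot n(\zeta,d)\Le Nw$, that is, $n(\zeta,d)\Le w$. The module $X_m$ is a quotient of $Y_m$, and the invariants of its composition factors lie in $\Theta_\varphi$. Hence
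$$
\dim_\cP X_m\Le w\sum_{(\zeta,d\gamma)\in\Theta_\varphi}d.
$$
This bound does not depend on $m$, and $\omega$ was an arbitrary nonzero element of $M'$.
\end{proof}

\begin{corollary}\label{cor:torsion}
The space $\Omega(\cM_k)$ contains no nonzero $\Gamma$-torsion form.
\end{corollary}
\begin{proof}
Otherwise, such a form lies in $\Omega(K)$ for a closed field $K\subset\cM_k$ of finite transcendence degree with $\nu K=K$. Put
$$
L=\langle\sigma_\gamma K\mid\gamma\in\Gamma\rangle,\qquad M=\Omega(L)=\cP[\Gamma]\,\Omega(K).
$$
Then $L\subset\cE$ by Proposition~\ref{prop:eisenstein}, and $M$ satisfies the hypotheses of Proposition~\ref{prop:module}. Let $\gamma$ be given by that proposition. By its first assertion and Lemma~\ref{lem:forms}, there is a $\sigma_\gamma$-algebraic series $u\in L\setminus\cF$. By its second assertion, applied to $du$, the numbers
$$
\trdeg\big(\cF_0(\sigma_\gamma^i\nu^mu\mid i\in\Z)/\cF_0\big)=\dim_\cP\cP[\Z\gamma]\,\nu^mdu
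$$
are bounded. Proposition~\ref{prop:bounded} now gives $u\in\cF$, a contradiction.
\end{proof}

\subsection{Linear disjointness}
\begin{lemma}\label{lem:intersection}
For $k\Ge2$, the intersection of the skew fields $Q(k^m\Gamma)$, $m\Ge0$, is $\cP$.
\end{lemma}
\begin{proof}
Every nonzero $\rho$ in the intersection has $e(\rho)\in\bigcap_mk^m\Gamma=0$. So $\rho=\rho_1^{-1}\rho_2$ with $\rho_1,\rho_2\in\cP[\Gamma]$ and $e(\rho_1)=e(\rho_2)$. Choose $a\in\cP$ such that $\rho_1a$ and $\rho_2$ have the same highest term. Then either $\rho=a$ or $e(\rho-a)<0$. Since $\rho-a$ also lies in the intersection, $\rho=a$.
\end{proof}

\begin{theorem}\label{thm:main}
The field $\cM^{(c)}$ depends only on the class of $c\in\C^*$ modulo roots of unity. If the classes of $c_1,\ldots,c_n$ are pairwise distinct, then $\cM^{(c_1)},\ldots,\cM^{(c_n)}$ are linearly disjoint over $\cF$.
\end{theorem}
\begin{proof}
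The first assertion follows from Lemma~\ref{lem:periodic}. For the second, we may assume that $c_i=e^{\lambda_i}$ with distinct $\lambda_i\in\Lambda$. Let $\Gamma$ contain the $\lambda_i$, and write $R=\cP[\Gamma]$ and $Q=Q(\Gamma)$. The space $\Omega(\cM)$ is the union of the spaces
$$
V_1=0,\qquad V_k=\Omega(\cM_2)+\cdots+\Omega(\cM_k).
$$
We show by induction on $k$ that the natural map $Q\otimes_\cP V_k\to Q\otimes_R\Omega$ is injective. This implies that $R\otimes_\cP\Omega(\cM)\to\Omega$ is injective. In other words, the sum of the $\sigma_\gamma\Omega(\cM)$, $\gamma\in\Gamma$, is direct, which is what we need.

Let $k\Ge2$ and $\nu=\mu_k^{-1}$. It suffices to prove injectivity on $Q\otimes_\cP V$ for $V=V_{k-1}+\Omega(K)$, where $K\subset\cM_k$ is a closed field of finite transcendence degree with $\nu K=K$. By Lemma~\ref{lem:periodic}, $\nu V=V$. Let
$$
J=\ker\big(Q\otimes_\cP V\to Q\otimes_R\Omega\big).
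$$
By the induction hypothesis, $J$ embeds into $Q\otimes_\cP(V/V_{k-1})$. So $J$ has finite dimension over $Q$.

The endomorphism $\nu$ of $R$ extends to an isomorphism of $Q$ onto $Q(k\Gamma)$. The map $\nu\otimes\nu$ sends $J$ into itself. It preserves linear independence over $Q$, because $\nu$ is bijective on $V$ and the rank of a matrix does not change under extension of skew fields. Hence its $m$th power sends a basis of $J$ to a basis of $J$ contained in $Q(k^m\Gamma)\otimes_\cP V$.

Fix an ordered $\cP$-basis of $V$; only finitely many of its vectors are involved in $J$. The reduced row echelon basis of $J$ is unique and can be computed from any basis of $J$ by row operations. So its coordinates lie in $Q(k^m\Gamma)$ for every $m$, and hence in $\cP$, by Lemma~\ref{lem:intersection}. Thus $J=Q\otimes_\cP T$, where $T=J\cap V$ is the space of $\Gamma$-torsion forms in $V$.

The space $T$ has finite dimension and $\nu T\subset T$, so $\nu T=T$ and all its elements are $\mu_k$-finite. Lemma~\ref{lem:forms}, with $L=\cP$, gives $T\subset\Omega(\cM_k)$. By Corollary~\ref{cor:torsion}, $T=0$. Therefore, $J=0$.
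\end{proof}

\begin{corollary}\label{cor:independent}
Let $f_1,\ldots,f_n\in\C((z))$ be transcendental over $\C(z)$, each satisfying an algebraic Mahler equation in some base. Let $c_1,\ldots,c_n\in\C^*$ be pairwise distinct modulo roots of unity. Then $f_1(c_1z),\ldots,f_n(c_nz)$ are algebraically independent over $\C(z)$. If, moreover, no $f_i$ satisfies an algebraic differential equation over $\C(z)$, then these series together with all their derivatives are algebraically independent over $\C(z)$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:periodic}, $f_i(c_iz)$ and all its derivatives lie in $\cM^{(c_i)}$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Algebraic $q$-difference equations}
We allow equations in several dilations at once. Call $g\in\cP$ \emph{dilation algebraic} if there is a finitely generated subgroup $\Delta\subset\C$ with $\Delta\cap2\pi i\Q=0$ such that the family $(\sigma_\delta g)_{\delta\in\Delta}$ is algebraically dependent over $\C(z)$. For a Laurent series, this means that the series $g(q_1^{i_1}\cdots q_r^{i_r}z)$ satisfy a nontrivial algebraic relation for some multiplicatively independent $q_1,\ldots,q_r$. The case $r=1$ is equation~\eqref{eq:qdiff}.

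\begin{theorem}\label{thm:q}
Let $\cD$ be the closed field generated by all $\cM^{(c)}$, $c\in\C^*$, and let $\cQ$ be the closed field generated by all dilation algebraic series. Then $\cD$ and $\cQ$ are linearly disjoint over $\cF$. In particular, a series that satisfies both~\eqref{eq:mahler} and~\eqref{eq:qdiff}, with $q$ not a root of unity, is algebraic.
\end{theorem}
\begin{proof}
Let $g\in\C((z^{1/d}))$ and $\Delta$ be as in the definition, so that $\rho\,dg=0$ for some $0\ne\rho\in\cP[\Delta]$. For $N\Ge1$, the modules $\cP[\Delta]$ and $\cP[\Delta]\rho$ are free of the same finite rank over $\cP[N\Delta]$. Their quotient is therefore a torsion $\cP[N\Delta]$-module, and $dg$ is $N\Delta$-torsion.

The projection $\delta\mapsto\delta'$ of $\C$ onto $\Lambda$ is injective on $\Delta$. Choose $N$ such that $N(\delta-\delta')\in2\pi i d\,\Z$ for all $\delta\in\Delta$. Then $\sigma_{N\delta}g=\sigma_{N\delta'}g$. So $dg$ is $\Gamma$-torsion for a finitely generated $\Gamma\subset\Lambda$. It follows that every form in $\Omega(\cQ)$ has this property.

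By Theorem~\ref{thm:main}, $\Omega(\cD)=\bigoplus_{\lambda\in\Lambda}\sigma_\lambda\Omega(\cM)$. This is a free $\cP[\Gamma]$-module for every such $\Gamma$. Hence $\Omega(\cD)\cap\Omega(\cQ)=0$.
\end{proof}

\subsection{Pairs of monomial substitutions}
For a substitution $\phi(z)=az^k$, say that $f\in\C((z))$ \emph{satisfies a $\phi$-equation} if the family $f,f\circ\phi,f\circ\phi\circ\phi,\ldots$ is algebraically dependent over $\C(z)$.

\begin{theorem}\label{thm:monomial}
Let $\phi(z)=az^k$ and $\psi(z)=bz^l$, where $a,b\in\C^*$, $k\Ge2$, and $l\Ge1$. The following statements are equivalent:
\begin{enumerate}
\item the number $a^{l-1}/b^{k-1}$ is not a root of unity;
\item if transcendental series $f,g\in\C((z))$ satisfy a $\phi$-equation and a $\psi$-equation, respectively, then they are algebraically independent over $\C(z)$;
\item every series in $\C((z))$ that satisfies both a $\phi$-equation and a $\psi$-equation is algebraic.
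\end{enumerate}
\end{theorem}
\begin{proof}
Choose $c$ with $c^{k-1}=a$. A series $f$ satisfies a $\phi$-equation if and only if $f(z/c)\in\cM_k$. If $l\Ge2$, choose also $c'$ with $(c')^{l-1}=b$, and note that
$$
(c/c')^{(k-1)(l-1)}=a^{l-1}/b^{k-1}.
$$
So the first statement implies the second, by Theorem~\ref{thm:main} if $l\Ge2$ and by Theorem~\ref{thm:q} if $l=1$. The second implies the third, by taking $f=g$.

Suppose that the first statement fails. By the classical modular equations, the transcendental series $j$ lies in $\cM_m$ for every $m\Ge2$. Thus $j(cz)$ satisfies a $\phi$-equation. If $l\Ge2$, then $j(cz/c')\in\cM_l$ by Lemma~\ref{lem:periodic}, so $j(cz)$ satisfies a $\psi$-equation as well. If $l=1$, then $\psi$ has finite order, and every series satisfies a $\psi$-equation. In both cases, the third statement fails.
\end{proof}

\subsection{Examples}
\begin{example}
Consider the theta constant, the partition series, and the Thue--Morse product:
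$$
\vartheta(z)=\sum_{n\in\Z}z^{n^2},\qquad p(z)=\prod_{n\Ge1}(1-z^n)^{-1},\qquad h(z)=\prod_{n\Ge0}\big(1-z^{2^n}\big).
$$
Like $j$, they are transcendental. The closed field generated by the Eisenstein series $E_4$ and $E_6$ is stable under $\mu_2$ and contains $\vartheta$, $p$, and $j$. Also, $h(z)=(1-z)h(z^2)$. So all four series lie in $\cM_2$. By Theorems~\ref{thm:main} and~\ref{thm:q},
$$
\vartheta(z),\qquad j(2z),\qquad p\Big(\frac{3+4i}{5}\,z\Big),\qquad h(\pi z)
$$
are algebraically independent over $\cQ$. The field $\cQ$ contains $e^z$, all Weierstrass $\wp$-functions, all basic hypergeometric series in $z$ with base not a root of unity, and the Poincar\'e functions of all rational maps at repelling fixed points.
\end{example}

\begin{example}\label{ex:charp}
Corollary~\ref{cor:independent} fails in characteristic $p>0$. Over $\mathbb F_p(t)$, the series $f(z)=\sum_{n\Ge0}t^nz^{p^n}$ satisfies $f(z)=z+tf(z^p)$. It is additive, so
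$$
f(z)+f(tz)=f\big((1+t)z\big),
$$
although $1$, $t$, and $1+t$ are pairwise distinct modulo roots of unity. The series $f$ is transcendental. Indeed, otherwise the Zariski closure of its graph would be a proper algebraic subgroup of $\mathbb G_a^2$, and some nontrivial sum $\sum_ia_if^{p^i}$ with constant coefficients would be a polynomial. Comparing the coefficients of $z^{p^n}$ would give $\sum_ia_it^{(n-i)p^i}=0$ for all large $n$. This is impossible, because the elements $t^{p^i}$ are distinct.
\end{example}

\end{document}
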